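\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{\lVert #1\rVert_{\mathbb{T}}}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Clustering Needs Additive Structure:\\ Insertion Time for Every Probe Sequence and Every Load}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fixed-offset hash table stores a key $x$ in the first free slot among $h(x)+r_0,h(x)+r_1,\ldots$. At load factor $1-\eps$, its expected insertion time has order between $\eps^{-1}$ and $\eps^{-2}$, depending on how much clustering the offsets create. We show that clustering requires additive structure. For every offset sequence, every table size $n$, and every load up to the last free slot, an insertion makes more than $k$ probes with probability
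\[
O\Big(\eps^{-1}\sqrt{(E_k/k^4-1/n)\log\eps^{-1}}\Big),
\]
where $E_k$ counts the solutions of $a+b=c+d$ among the first $k$ offsets.

The method determines the insertion exponent of the offsets $\lfloor j^d\rfloor$ for every real $d>1$. The expected time is $\Theta(\eps^{-2/d})$ for $d<2$ and $\eps^{-1+o(1)}$ for $d\ge2$. For integer polynomials of degree at least three it is $(1+o(1))\eps^{-1}$, so cubic probing matches uniform probing, including the leading constant. We also show that quadratic probing fills an entire table in $O(n\log^3n)$ expected time, improving on $O(n^{3/2})$. The main tool is a Gaussian tail bound for weighted counts of free slots, which holds for all offset sequences.
\end{abstract}

\section{Introduction}

In 1957, Peterson \cite{Pet} studied two ways to resolve collisions in a hash table. In \defn{linear probing}, a key scans consecutive slots, starting from its hash, until it finds a free one. In \defn{uniform probing}, each key scans the table in its own random order. At load factor $1-\eps$, a uniform-probing insertion makes about $\eps^{-1}$ probes. Knuth \cite{Knu} showed that linear probing makes $\Theta(\eps^{-2})$, because its occupied slots gather into clusters.

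In 1968, Maurer \cite{Mau} suggested keeping the single hash value and changing the offsets. A \defn{fixed-offset} table with $n$ slots probes
\[
h(x)+r_0,\ h(x)+r_1,\ h(x)+r_2,\ \ldots \pmod n,
\]
and the choice $r_j=j^2$ is \defn{quadratic probing}. Until recently, such tables had been analyzed only at low load \cite{KX,GPWa}.

Hu, Kuszmaul, Liang, Walzer, Yu, and Zhou \cite{HKLa} analyzed \emph{random} offsets that grow like $j^d$, in tables that reorder their keys. Under the anti-Robin Hood ordering they found a transition at $d=2$, where the amortized insertion time changes from $\eps^{-2/d}$ to $\eps^{-1}$. They left open how explicit sequences behave. Two later papers give the best bounds we know of for explicit sequences with ordinary insertions. Guo, Pettie, and Wan \cite{GPWb} proved $O(\eps^{-2})$ for every offset sequence. Hu et al.\ \cite{HKLb} proved $\eps^{-1-o(1)}$ for the squares, when $n$ is prime and $\eps>1/\sqrt{\log n}$.

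Three questions remain.
\begin{enumerate}
\item What property of an offset sequence is responsible for clustering?
\item What is the effect of the degree $d$ for the actual offsets $\lfloor j^d\rfloor$? This is the third question of \cite{HKLa}. Is any degree as good as uniform probing?
\item What happens when the table is nearly or completely full, so that probe sequences wrap around it many times?
\end{enumerate}

\subsection{Contribution}

Let $T$ be the number of probes made by an insertion at load factor $1-\eps$. Keys never move, and all bounds on $T$ concern a single insertion, without amortization.

\paragraph{Clustering needs additive structure.}
The \defn{additive energy} $E_k$ is the number of solutions to $a+b=c+d\pmod n$ among the first $k$ offsets. It has order $k^3$ for linear probing, and it can be as small as order $k^2$. Our main result, Theorem~\ref{thm:energy}, implies that for every offset sequence and every $1/n\le\eps\le1/2$,
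\begin{equation}\label{eq:main}
\Pr[T>k]=O\left(\frac{\sqrt{\log\eps^{-1}}}{\eps}\cdot\sqrt{\frac{E_k}{k^4}-\frac1n}\right).
\end{equation}
So if $E_k\le k^{4-\alpha+o(1)}$, then all but a vanishing fraction of insertions take time $\eps^{-2/\alpha-o(1)}$. The exponent $2/\alpha$ is the best possible for each $\alpha\in[1,2]$.

\paragraph{Every degree.}
For the offsets $\lfloor j^d\rfloor$, we prove $\E T=\Theta(\eps^{-2/d})$ when $1<d<2$, and $\E T=\eps^{-1+o(1)}$ for all real $d\ge2$. The transition found in \cite{HKLa} therefore occurs without random offsets and without reordering.

\paragraph{Cubic probing matches uniform probing.}
For integer polynomials of degree at least three, we prove $\E T=(1+o(1))\eps^{-1}$. The average successful query then takes $(1+o(1))\ln\eps^{-1}$ probes, which meets Yao's lower bound for all greedy open-addressing schemes \cite{Yao}. Double hashing is known to match uniform probing \cite{GS,LM}, but it uses a second hash value to randomize the probe sequence of each key. As $\eps\to0$, one hash value and a fixed polynomial suffice.

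\paragraph{Full tables.}
Inequality~\eqref{eq:main} places no restriction on the load. For quadratic probing it gives $\E T=O(\eps^{-1}\log^2\eps^{-1})$ all the way to $\eps=1/n$. This covers both squares modulo a prime and triangular numbers modulo a power of two. A completely full table therefore has expected average successful query time $O(\log^3n)$, where \cite{GPWb} gives $O(\sqrt n)$.

\paragraph{What we do not prove.}
At $d=2$, our bound is two logarithms above the conjectured $O(\eps^{-1})$. For non-integer $d>2$, we determine only the exponent. We also do not claim that large energy always causes clustering.

\begin{table}[ht]
\centering
\caption{Expected insertion time at load factor $1-\eps$. ``Large $n$'' is defined in Section~\ref{sec:prelim}; for degree $d$ it means $n=\Omega(\eps^{-3d})$.}
\begin{tabular}{llll}
\toprule
offsets & insertion time & range & reference\\
\midrule
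arbitrary & $O(\eps^{-2})$ & all loads & \cite{GPWb}\\
quadratic & $\eps^{-1-o(1)}$ & $\eps>1/\sqrt{\log n}$ & \cite{HKLb}\\
\midrule
quadratic & $O(\eps^{-1}\log^2\eps^{-1})$ & all loads & Thm.~\ref{thm:full}\\
$\lfloor j^d\rfloor$, real $1<d<2$ & $\Theta(\eps^{-2/d})$ & large $n$ & Thm.~\ref{thm:degree}\\
$\lfloor j^d\rfloor$, real $d\ge2$ & $\eps^{-1+o(1)}$ & large $n$ & Thm.~\ref{thm:degree}\\
integer polynomial, degree $\ge3$ & $(1+o(1))\,\eps^{-1}$ & large $n$ & Cor.~\ref{cor:cubic}\\
any sequence with increasing gaps & $O(\eps^{-4/3}\log^{5/3}\eps^{-1})$ & large $n$ & Cor.~\ref{cor:convex}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Other related work}

The closest work is \cite{HKLb}. It shows that the free slots of a Poissonized table are positively associated and have summable covariances, and we use both facts. Its bound depends on the \emph{largest} overlap between a prefix of the offsets and a translate of that prefix. The largest overlap is polynomially large when $d<2$, and also once the offsets have wrapped around polynomially many times. Our new ingredient is an $\ell^2$ bound on the covariances, which replaces the largest overlap by a mean square. Zamir \cite{Zam} gave the first bound for all offset sequences at high load, namely $O(\eps^{-2}\log n)$, together with lower bounds on locality.

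Several of our techniques come from other areas. The coupling in Section~\ref{sec:gauss} is a form of Marton's sequential coupling \cite{Mar}. Comparing a conditioned input with a randomly perturbed one is familiar from entropy proofs of the sunflower lemma \cite{Rao}. Corollary~\ref{cor:level} is an analogue of Chang's inequality for independent bits; see \cite{IMR}. Section~\ref{sec:uniform} uses a covariance inequality of Newman \cite{New}, and the idea of Kleitman and Winston \cite{KW} that a small sample can determine a container for a set.

\subsection{Outline}

Section~\ref{sec:general} proves the general bound. Section~\ref{sec:uniform} gives a criterion for matching uniform probing. Section~\ref{sec:concrete} applies the general bound to particular sequences, and Section~\ref{sec:lower} proves the lower bounds. The appendices contain the proofs of the preliminary facts and two exponential-sum estimates.

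\section{Preliminaries}\label{sec:prelim}

The slots are the elements of an abelian group $G$ of order $n$. In all applications $G=\Z_n$. An \defn{offset sequence} is an enumeration $r_0,\ldots,r_{n-1}$ of $G$, and $S_k=\{r_0,\ldots,r_{k-1}\}$. Hashes are independent and uniform on $G$. A key with hash $h$ takes the first free slot among $h+r_0,h+r_1,\ldots$. A key that arrives at a full table is dropped.

Throughout, $1/n\le\eps\le1/2$, the number $m=(1-\eps)n$ is an integer, and $L=\ln\eps^{-1}$. The variable $T$ counts the probes of the $(m+1)$-st insertion. Norms of functions on $G$ use counting measure, and $x_+=\max(x,0)$.

\paragraph{Free slots.}
A \defn{fixed-load table} receives exactly $m$ keys. A \defn{Poisson table} receives $N$ keys, where $N$ is Poisson with mean at most $n$ and is independent of the hashes. In either table, let $F$ be the set of free slots and let $F_z$ indicate $z\in F$. The law of $F$ is invariant under translations. In particular, in the fixed-load table,
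\[
\Pr[T>k]=\Pr[F\cap S_k=\emptyset].
\]
Define the \defn{free density} and the \defn{excess function} by
\[
\phi=\Pr[0\in F],\qquad c(z)=\Pr[z\in F\mid0\in F]-\phi .
\]
Thus $\Cov(F_x,F_{x+z})=\phi\,c(z)$.

The next three facts are known from \cite{HKLb,GPWb}. Appendix~\ref{app:prelim} gives short proofs.

\begin{lemma}[Stability]\label{lem:stable}
Suppose one extra key is added anywhere in an insertion sequence. Then every slot that was occupied at the end is still occupied at the end, and at most one further slot is.
\end{lemma}

\begin{lemma}[Association]\label{lem:assoc}
In a Poisson table, any two nondecreasing functions of $(F_z)_{z\in G}$ have nonnegative covariance. Moreover, $c\ge0$ and $\|c\|_1\le1/\phi$. If $\E N=(1-u)n$ with $u>0$, then $u\le\phi\le u+1/(4un)$.
\end{lemma}

\begin{lemma}[Long insertions]\label{lem:far}
For every offset sequence and every $k$, we have $\Pr[T>k]\le2e^{-\eps^2k/2}$.
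\end{lemma}

Put $K=\lceil\eps^{-3}\rceil$. Lemma~\ref{lem:far} gives
\begin{equation}\label{eq:sum}
\E T=\sum_{k=0}^{K}\Pr[T>k]+O(1).
\end{equation}

\paragraph{Integer sequences.}
An integer sequence $0\le r_0<r_1<\cdots$ defines an offset sequence on $\Z_n$: use the terms below $n$, and then the remaining residues in any order. We say that $n$ is \defn{large} if $n>4r_K$. In that case $n\ge\eps^{-3}$, and sums of up to four elements of $S_K$ do not wrap around. Hidden constants may depend on the integer sequence, but not on $n$ or $\eps$.

\section{Upper Bounds for Arbitrary Offset Sequences}\label{sec:general}

For a probability distribution $\mu$ on $G$, define its \defn{difference profile}
\[
R_\mu(z)=\sum_{x\in G}\mu(x)\mu(x+z)-\frac1n .
\]
It measures how far the difference of two independent samples from $\mu$ is from uniform. This section proves the following theorem.

\begin{theorem}[Energy bound]\label{thm:energy}
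There is an absolute constant $C$ with the following property. Take any offset sequence on any $G$, any $1/n\le\eps\le1/2$, and any probability distribution $\mu$ on $S_k$. For every decomposition $R_\mu=R'+R''$,
\[
\Pr[T>k]\le C\left(\frac{\|R'\|_\infty}{\eps^2}+\frac{\sqrt L\,\|R''\|_2}{\eps}\right).
\]
\end{theorem}

If $\mu$ is uniform on $S_k$, then $\|R_\mu\|_2^2=E_k/k^4-1/n$. Taking $R'=0$ gives \eqref{eq:main}.

\subsection{Intuition of the Proof}

\paragraph{Observation 1: it suffices to show that $c$ is spread out.}
The variance of the number of free slots in $S_k$ is governed by the inner product of $R_\mu$ and $c$. Lemma~\ref{lem:assoc} bounds the total mass of $c$ by about $\eps^{-1}$. However, it allows all of this mass to sit on the $\eps^{-1}$ most popular differences. We will prove $\|c\|_2^2=O(L)$, so that a mass of $\eps^{-1}$ needs nearly $\eps^{-2}$ slots.

\paragraph{Observation 2: conditioning acts like a small change of load.}
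Condition on any event of probability $e^{-H}$. For each $\delta>0$, the conditioned input contains an \emph{unconditioned} input whose load is lower by $\delta$, apart from $O(H/\delta)$ exceptional keys on average. By stability, each exceptional key accounts for at most one free slot.

\paragraph{Putting the pieces together.}
The unconditioned table is symmetric, so each of its slots is free with probability at most $\phi+\delta$. Hence only $O(H/\delta^2)$ slots can gain $2\delta$ in probability from the conditioning. Using all values of $\delta$ together gives an $\ell^2$ bound of $O(\sqrt H)$. The event $0\in F$ has $H\le L$. The argument never needs to know \emph{where} an exceptional key has its effect, and so it applies to all offset sequences.

\subsection{A Gaussian Tail Bound for Free Slots}\label{sec:gauss}

\begin{theorem}\label{thm:gauss}
In a fixed-load or Poisson table with any offset sequence, every $f:G\to[0,\infty)$ satisfies
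\[
\E\exp\Big(\sum_z f(z)(F_z-\phi)\Big)\le\exp\big(\|f\|_2^2/2\big).
\]
\end{theorem}

\begin{proof}
Consider an input $x=(x_1,\ldots,x_M)$ of independent symbols from $G\cup\{\bot\}$, where $\bot$ means that no key arrives. Each symbol has law $\nu$, with $\nu(z)=\pi/n$ for $z\in G$ and $M\pi\le n$. Taking $\pi=1$ and $M=m$ gives the fixed-load table. Letting $M\to\infty$ with $M\pi$ fixed, the law of $F$ converges to that of the Poisson table. So it suffices to treat this model. Write $P$ for the law of the input and $F(x)$ for its free set.

Let $\Phi=\sum_zf(z)(F_z-\phi)$, and let $Q$ be the law with density $e^\Phi/\E_Pe^\Phi$ with respect to $P$. Put $a(z)=Q[z\in F]-\phi$, and let $H=\E_Q\ln(Q/P)$ be the relative entropy. Then
\begin{equation}\label{eq:gibbs}
\ln\E_Pe^\Phi=\sum_zf(z)a(z)-H .
\end{equation}
We will show that $\|a_+\|_2^2\le2H$. Since $f\ge0$, this bounds \eqref{eq:gibbs} by $\|f\|_2\|a_+\|_2-\|a_+\|_2^2/2\le\|f\|_2^2/2$.

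\paragraph{The coupling.}
Let $q_i$ be the conditional law of $x_i$ given $x_1,\ldots,x_{i-1}$ under $Q$, and put $u_i=q_i/\nu$ on the support of $\nu$. Fix $\delta\in[0,1]$. Let $\nu_\delta$ give mass $(1-\delta)\nu(z)$ to each $z\in G$, and the remaining mass to $\bot$.

Generate pairs $(x_i,y_i)$ one at a time. Given the earlier pairs, draw $(x_i,y_i)$ from a maximal coupling of $q_i$ and $\nu_\delta$. Then $x$ has law $Q$, and the $y_i$ are independent with law $\nu_\delta$. Let $B$ count the indices with $y_i\in G$ and $y_i\ne x_i$. By maximality,
\[
\E B=\sum_i\E_Q\sum_{z\in G}\nu(z)\big(1-u_i(z)-\delta\big)_+ .
\]

\paragraph{Comparing the two tables.}
Deleting these $B$ keys from $y$ leaves a subsequence of the keys of $x$. By Lemma~\ref{lem:stable}, $|F(x)\setminus F(y)|\le B$.

The input $y$ has the law of a $P$-input in which each key is deleted with probability $\delta$. These deletions add at most $\delta M\pi\le\delta n$ free slots in expectation. The law of $F(y)$ is translation invariant, so $\Pr[z\in F(y)]\le\phi+\delta$ for every $z$. It follows that $\Pr[z\in F(x)\setminus F(y)]\ge(a(z)-\delta)_+$. Summing over $z$ gives
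\[
\sum_z\big(a(z)-\delta\big)_+\le\sum_i\E_Q\sum_{z\in G}\nu(z)\big(1-u_i(z)-\delta\big)_+ .
\]

\paragraph{Integrating over $\delta$.}
For $t\le1$ we have $\int_0^1(t-\delta)_+\,d\delta=t_+^2/2$. Also, $(1-u)_+^2/2\le u\ln u-u+1$ for all $u\ge0$. Therefore
\[
\frac12\|a_+\|_2^2\le\sum_i\E_Q\sum_{z\in\operatorname{supp}\nu}\nu(z)\big(u_i(z)\ln u_i(z)-u_i(z)+1\big)=H,
\]
where the equality is the chain rule for relative entropy.
\end{proof}

\begin{corollary}\label{cor:level}
For every event $A$ of positive probability, which may depend on additional randomness,
\[
\sum_z\big(\Pr[z\in F\mid A]-\phi\big)_+^2\le2\ln\frac1{\Pr[A]} .
\]
In particular, $\|c_+\|_2^2\le2\ln(1/\phi)$.
\end{corollary}

\begin{proof}
Let $f(z)=(\Pr[z\in F\mid A]-\phi)_+$, and define $\Phi$ as above. Then $\E[\Phi\mid A]=\|f\|_2^2$. Jensen's inequality and Theorem~\ref{thm:gauss} give $e^{\|f\|_2^2}\le\E[e^\Phi\mid A]\le e^{\|f\|_2^2/2}/\Pr[A]$.
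\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}

Let $V=\sum_z(\mu(z)-1/n)F_z$. In either kind of table $\E V=0$, and
\begin{equation}\label{eq:var}
\E V^2=\phi\sum_zR_\mu(z)c(z)\le\phi\big(\|R'\|_\infty\|c\|_1+\|R''\|_2\|c\|_2\big).
\end{equation}
If $F\cap S_k=\emptyset$, then $V=-|F|/n$. By \eqref{eq:var}, it is enough to find a table in which
\begin{equation}\label{eq:four}
\phi\le2\eps,\qquad\|c\|_1\le2/\eps,\qquad\|c\|_2^2\le2L+1,\qquad\Pr[T>k]=O(\E V^2/\eps^2).
\end{equation}

\paragraph{The case $\eps\le n^{-1/2}$.}
Use the fixed-load table, where $\phi=\eps$ and $|F|=\eps n$. Then $\|c\|_1\le2\eps n\le2/\eps$. Since $c\ge-\eps$, the negative values of $c$ contribute at most $\eps^2n\le1$ to $\|c\|_2^2$. The positive values contribute at most $2L$ by Corollary~\ref{cor:level}. Finally, $\Pr[T>k]\le\Pr[V=-\eps]\le\E V^2/\eps^2$.

\paragraph{The case $\eps>n^{-1/2}$.}
Use the Poisson table with mean $m$. Lemma~\ref{lem:assoc} and Corollary~\ref{cor:level} give the first three parts of \eqref{eq:four}. The event $m\le N\le m+\sqrt m/2$ has positive probability for each $m$, and this probability has a positive limit as $m\to\infty$. So it is at least an absolute constant $p_0>0$. The event is independent of the first $m$ hashes, and it implies $|F|\ge\eps n/2$. If it occurs and the first $m$ keys fill $S_k$, then $V\le-\eps/2$. Hence $p_0\Pr[T>k]\le4\,\E V^2/\eps^2$. \qed

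\section{Matching Uniform Probing}\label{sec:uniform}

We now use Theorem~\ref{thm:gauss} to find the leading constant for a broad class of sequences. For an increasing integer sequence, let $\rho_k(z)$ count the ordered pairs of \emph{distinct} elements of $S_k$ with difference $z$. Let $J_k$ count the solutions of $s_1+\cdots+s_4=s_5+\cdots+s_8$ in $S_k$.

\begin{theorem}\label{thm:uniform}
Suppose that $\|\rho_k\|_\infty\le k^{o(1)}$, and that $J_k=O(k^{6-\kappa})$ for some constant $\kappa\in(0,1)$. Then, as $\eps\to0$ and uniformly over large $n$,
\[
\E T=(1+o(1))\,\eps^{-1}.
\]
\end{theorem}

By Cauchy--Schwarz, $J_k=\Omega(k^8/r_k)$. The second hypothesis thus requires growth faster than quadratic.

\begin{corollary}\label{cor:cubic}
Let $p$ be a polynomial of degree $d\ge3$ with integer coefficients, nonnegative and increasing on $\{0,1,2,\ldots\}$. The offsets $r_j=p(j)$ have $\E T=(1+o(1))\eps^{-1}$ for large $n$.
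\end{corollary}

\begin{proof}
If $p(i)-p(j)=z\ne0$, then $i-j$ divides $z$, and each value of $i-j$ allows at most $d-1$ values of $j$. The divisor bound gives $\|\rho_k\|_\infty\le k^{o(1)}$. Hua's lemma \cite[Theorem 4]{Hua} states that
\[
\int_0^1\Big|\sum_{j<k}e^{2\pi i\theta p(j)}\Big|^{2^s}d\theta\le k^{2^s-s+o(1)}\qquad(1\le s\le d).
\]
With $s=3$, this says $J_k\le k^{5+o(1)}$.
\end{proof}

Set $\gamma=\kappa/48$ and $k_1=\lceil\eps^{-1-\gamma}\rceil$. We work in a Poisson table with $\eps/2\le\phi\le2\eps$, and define
\[
\Delta_k=\sum_{\substack{s,s'\in S_k\\ s\ne s'}}\Cov(F_s,F_{s'})=\phi\sum_z\rho_k(z)c(z).
\]
By Lemma~\ref{lem:assoc}, $\Delta_k$ is nondecreasing in $k$, and
\begin{equation}\label{eq:crude}
\Delta_k\le\|\rho_k\|_\infty\le\eps^{-o(1)}\qquad(k\le K).
\end{equation}
We need to improve this to a polynomially small bound at $k=k_1$.

\subsection{Crowded Slots Are Rarely Free}

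Think of a slot as crowded if unusually many free slots share a probe sequence with it. Crowded slots are rare, and a small random sample of $F$ is enough to locate them. By Corollary~\ref{cor:level}, a small sample carries too little information to point to a small set that holds many free slots.

\begin{lemma}\label{lem:delta}
We have $\Delta_{k_1}=O(\eps^{2\gamma})$.
\end{lemma}

\begin{proof}
Write $k=k_1$, $\rho=\rho_k$, and $b=\|\rho\|_\infty\le\eps^{-o(1)}$. Call a quantity \emph{negligible} if it is $O(\eps^A)$ for every constant $A$. Define
\[
Y_x=\sum_z\rho(z)(F_{x+z}-\phi),\qquad y=\eps k^2=\Theta(\eps^{-1-2\gamma}),\qquad\tau=\eps^{-1+2\gamma}.
\]
Then $\Delta_k=\E[F_0Y_0]$.

\paragraph{Step 1: tails of $Y_0$.}
Since $\|\rho\|_2^2\le bk^2$, Theorem~\ref{thm:gauss} gives $\Pr[Y_0>y]\le\exp(-y^2/(2bk^2))$, which is negligible. Next, the convolution $\rho*\rho$ satisfies $\|\rho*\rho\|_2^2\le J_k$. As $c\ge0$, Corollary~\ref{cor:level} gives
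\[
\Var Y_0=\phi\sum_z(\rho*\rho)(z)\,c(z)=O\big(\eps\,k^{3-24\gamma}\sqrt L\big)\le\eps^{-2+21\gamma-o(1)}.
\]
By Chebyshev's inequality, $\Pr[Y_0>\tau]\le\eps^{17\gamma-o(1)}$.

\paragraph{Step 2: estimating $Y$ from a sample.}
Let $Z$ contain each free slot independently with probability $s=\eps^{1-7\gamma}$. Put
\[
\widehat Y_x=\sum_z\rho(z)\big(s^{-1}\one[x+z\in Z]-\phi\big),\qquad D=\{x:\widehat Y_x>2\tau\}.
\]
Fix any $F$ with $Y_0\le y$, so that $\sum_z\rho(z)F_z\le3y$. Then $\widehat Y_0-Y_0$ is a sum of independent centered terms. Each has magnitude at most $b/s$, and their total variance is at most $3yb/s\le\eps^{-2+5\gamma-o(1)}$. Since $\tau^2=\eps^{-2+4\gamma}$ and $\tau\le y$, Bernstein's inequality shows that $|\widehat Y_0-Y_0|>\tau$ has negligible probability. Thus the event
\[
\mathcal B=\{Y_0>y\}\cup\{|\widehat Y_0-Y_0|>\tau\}
\]
has negligible probability. By Step 1, $\beta:=\Pr[0\in D]\le\eps^{17\gamma-o(1)}$.

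\paragraph{Step 3: few free slots lie in $D$.}
The set $D$ is determined by $Z$. For each possible value $Z_0$ of $Z$, Corollary~\ref{cor:level} and Cauchy--Schwarz give
\[
\E\big[|F\cap D|\bigm|Z=Z_0\big]\le\phi|D|+\sqrt{2|D|\ln(1/\Pr[Z=Z_0])}.
\]
Each slot lies in $Z$ with probability $s\phi$. By subadditivity, the Shannon entropy of $Z$ satisfies $H(Z)\le n\,s\phi\ln(e/(s\phi))\le n\,\eps^{2-7\gamma-o(1)}$. Now average over $Z_0$, apply Cauchy--Schwarz again, and use translation invariance:
\[
\Pr[0\in F\cap D]\le\phi\beta+\sqrt{2\beta H(Z)/n}\le\eps^{1+5\gamma-o(1)}.
\]

Outside $\mathcal B$, the inequality $Y_0>3\tau$ implies $0\in D$. Also, $Y_0\le k^2$ always. Therefore
\[
\Delta_k\le3\tau\phi+y\Pr[0\in F\cap D]+k^2\Pr[\mathcal B]\le O(\eps^{2\gamma})+\eps^{3\gamma-o(1)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}

The lower bound is Proposition~\ref{prop:lower-all}. For the upper bound, fix $t\in(0,1]$ and let $\Pi_j=\prod_{i<j}(1-tF_{r_i})$. Then
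\[
\E\Pi_{j+1}=(1-t\phi)\,\E\Pi_j-t\Cov(\Pi_j,F_{r_j}).
\]
The function $\Pi_j+t\sum_{i<j}F_{r_i}$ is nondecreasing in $F$. So Lemma~\ref{lem:assoc} gives $-\Cov(\Pi_j,F_{r_j})\le t\sum_{i<j}\Cov(F_{r_i},F_{r_j})$. By induction,
\[
\Pr[F\cap S_k=\emptyset]\le\E\Pi_k\le(1-t\phi)^k+t^2\Delta_k .
\]
For $k\le k_1$, take $t=1$ and use Lemma~\ref{lem:delta}. For $k_1<k\le K$, take $t=8L/(\eps k)$, which is at most $1$ for small $\eps$, and use \eqref{eq:crude}. This yields
\[
\sum_{k=0}^K\Pr[F\cap S_k=\emptyset]\le\frac1\phi+O(k_1\eps^{2\gamma})+K\eps^4+\sum_{k>k_1}\frac{\eps^{-o(1)}}{(\eps k)^2}\le\frac1\phi+\eps^{-1+\gamma-o(1)}.
\]

Finally, choose the Poisson table with mean $m+\eps^{5/4}n$. Since $n\ge\eps^{-3}$, Lemma~\ref{lem:assoc} gives $\phi=(1+o(1))\eps$, and Chebyshev's inequality gives $\Pr[N\ge m]\ge1-\sqrt\eps$. Hence $(1-\sqrt\eps)\Pr[T>k]\le\Pr[F\cap S_k=\emptyset]$, and the theorem follows from \eqref{eq:sum}. \qed

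\section{Upper Bounds for Particular Sequences}\label{sec:concrete}

\subsection{Offsets of Every Real Degree}

\begin{theorem}\label{thm:degree}
Fix a real $d>1$, let $r_j=\lfloor j^d\rfloor$, and let $n$ be large. Then
\[
\E T=\begin{cases}\Theta(\eps^{-2/d})&\text{if }d<2,\\ \eps^{-1+o(1)}&\text{if }d\ge2.\end{cases}
\]
\end{theorem}

The arithmetic input is the following counting theorem.

\begin{theorem}[Robert and Sargos {\cite[Theorem 2]{RS}}]\label{thm:rs}
Fix a real $\alpha\ne0,1$ and $\eta>0$. For all integers $M\ge2$ and all $\delta>0$, the number of integer quadruples in $(M,2M]^4$ with $|j_1^\alpha+j_2^\alpha-j_3^\alpha-j_4^\alpha|\le\delta M^\alpha$ is $O(M^{2+\eta}+\delta M^{4+\eta})$.
\end{theorem}

For $d<2$, the first $k$ offsets lie in an interval of length $k^d$, and this alone makes their energy large. The next lemma, proved in Appendix~\ref{app:small}, puts that effect in $R'$ and shows that the remainder is small.

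\begin{lemma}\label{lem:split}
Let $1<d<2$, let $n$ be large, and let $k_0\le k\le K$ for a suitable constant $k_0$. Some distribution $\mu$ on $S_k$ has $R_\mu=R'+R''$ with $\|R'\|_\infty=O(k^{-d})$ and $\|R''\|_2\le k^{-1+o(1)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The lower bounds are Propositions~\ref{prop:lower-all} and~\ref{prop:lower-d}. For $d<2$, Theorem~\ref{thm:energy} and Lemma~\ref{lem:split} give
\begin{equation}\label{eq:tail-d}
\Pr[T>k]=O\big(\eps^{-2}k^{-d}\big)+\eps^{-1-o(1)}k^{-1}\qquad(k_0\le k\le K).
\end{equation}
Use this in \eqref{eq:sum} for $k>k_0\eps^{-2/d}$, and bound the earlier terms by $1$. The result is $O(\eps^{-2/d})+\eps^{-1-o(1)}=O(\eps^{-2/d})$.

For $d\ge2$ and $5\le k\le K$, let $M=\lfloor(k-1)/2\rfloor$, and let $\mu$ be uniform on $\{r_j:M<j\le2M\}$. A solution of $r_{j_1}+r_{j_2}=r_{j_3}+r_{j_4}$ satisfies $|j_1^d+j_2^d-j_3^d-j_4^d|\le2$. By Theorem~\ref{thm:rs}, there are at most $M^{2+o(1)}$ solutions, so $\|R_\mu\|_2\le k^{-1+o(1)}$. Theorem~\ref{thm:energy} gives $\Pr[T>k]\le\eps^{-1-o(1)}/k$, and \eqref{eq:sum} completes the proof.
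\end{proof}

\subsection{Quadratic Probing up to a Full Table}

We treat the two standard forms of quadratic probing. In the \defn{prime form}, $n$ is an odd prime, and the offsets are $j^2$ for $0\le j<n/2$, followed by the other residues in any order. In the \defn{triangular form}, $n$ is a power of two and $r_j=j(j+1)/2$. These offsets enumerate $\Z_n$ \cite{HD}.

\begin{theorem}\label{thm:full}
In both forms, $\E T=O(\eps^{-1}\log^2\eps^{-1})$ for all $1/n\le\eps\le1/2$. Filling the whole table takes $O(n\log^3n)$ probes in expectation.
\end{theorem}

The proof uses an energy estimate that holds however many times the offsets wrap around. We prove it in Appendix~\ref{app:quad}.

\begin{lemma}\label{lem:quad}
In both forms, for $k_0\le k\le n/2$ with $k_0$ an absolute constant, some distribution $\mu$ on $S_k$ has $\|R_\mu\|_2=O(\sqrt{\log k}/k)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
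We may assume $n\ge2k_0$. Theorem~\ref{thm:energy} and Lemma~\ref{lem:quad} give $\Pr[T>k]=O(\sqrt{L\log k}/(\eps k))$ for $k_0\le k\le n/2$. The bound extends to larger $k$, because the tail is nonincreasing and $T\le n$. Now \eqref{eq:sum} gives $\E T=O(L^2/\eps)$. The first half of the insertions cost $O(n)$ in total, and the rest cost $O\big(\sum_{f\le n/2}(n/f)\log^2n\big)=O(n\log^3n)$.
\end{proof}

\subsection{Sequences with Increasing Gaps}

No algebraic formula is needed to beat linear probing by a polynomial factor.

\begin{corollary}\label{cor:convex}
If the gaps $r_{j+1}-r_j$ are strictly increasing and $n$ is large, then $\E T=O(\eps^{-4/3}L^{5/3})$.
\end{corollary}

\begin{proof}
Schoen and Shkredov \cite{SS} show that a set $S$ of $k\ge2$ numbers with strictly increasing gaps has $\sum_z|S\cap(S+z)|^3=O(k^3\log k)$. For $k\le K$ we have $n=\Omega(k^2)$. So the uniform distribution $\mu$ on $S_k$ has $\|R_\mu\|_3=O(L^{1/3}/k)$. Let $R'$ be the part of $R_\mu$ where $|R_\mu|\le\theta:=\|R_\mu\|_3\,\eps^{2/3}L^{1/3}$. The remainder has $\|R''\|_2^2\le\|R_\mu\|_3^3/\theta$. Theorem~\ref{thm:energy} gives $\Pr[T>k]=O(\eps^{-4/3}L^{2/3}/k)$, and we conclude by \eqref{eq:sum}.
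\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first show that no offset sequence beats the leading constant of uniform probing.

\begin{proposition}\label{prop:lower-all}
For every offset sequence and every $n\ge\eps^{-3}$, we have $\E T\ge(1-o(1))\eps^{-1}$ as $\eps\to0$.
\end{proposition}

\begin{proof}
Take the Poisson table with mean $m-\eps^{5/4}n$. It has $\phi=(1+o(1))\eps$ and $\Pr[N>m]\le\sqrt\eps$. By association, $\Pr[F\cap S_k=\emptyset]\ge(1-\phi)^k$. Hence $\Pr[T>k]\ge(1-\phi)^k-\sqrt\eps$. Sum over $0\le k\le L/\eps$.
\end{proof}

For $d<2$ we follow the plan of \cite[Section 5]{HKLa}. Overloaded intervals force keys to travel far, and the upper bound is then used to locate the resulting cost.

\begin{proposition}\label{prop:lower-d}
For $r_j=\lfloor j^d\rfloor$ with $1<d<2$, and large $n$, we have $\E T=\Omega(\eps^{-2/d})$.
\end{proposition}

\begin{proof}
We may assume that $\eps$ is small. Let $\ell=\lceil\eps^{-2}\rceil$, and let $I$ be a cyclic interval of $\ell$ slots. The number $N_I$ of the first $m$ keys that hash to $I$ is binomial, with mean $\ell-\Theta(\eps^{-1})$ and standard deviation $\Theta(\eps^{-1})$. By the Berry--Esseen theorem, $\E(N_I-\ell)_+=\Omega(\eps^{-1})$. At least $(N_I-\ell)_+$ keys hash to $I$ and are stored outside it.

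Let $T_i$ be the cost of the $i$-th insertion. That key is stored at an offset of at most $T_i^d$. So at most $\min(T_i^d,\ell)\le\ell^{1-1/d}T_i$ of the $n$ intervals contain its hash but not its slot. Summing over all intervals gives
\[
\sum_{i\le m}\E T_i=\Omega\big(n\eps^{-1}\ell^{1/d-1}\big)=\Omega\big(n\eps^{1-2/d}\big).
\]
By the upper bound in Theorem~\ref{thm:degree}, the insertions at load below $1-A\eps$ contribute $O(n(A\eps)^{1-2/d})$. For a large enough constant $A$, this is at most half of the total. The other insertions number at most $A\eps n$, and each has expected cost at most $\E T$. Hence $\E T=\Omega(\eps^{-2/d})$.
\end{proof}

This also shows that the exponent in \eqref{eq:main} is sharp. For $1<d<2$, Theorem~\ref{thm:rs} on dyadic blocks gives $E_k\le k^{4-d+o(1)}$, since the fourth root of the energy is subadditive under unions. By \eqref{eq:tail-d}, the terms with $k>A\eps^{-2/d}$ make up less than half of $\E T$ when $A$ is a large constant. So $T=\Omega(\eps^{-2/d})$ with probability $\Omega(1)$.

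\appendix

\section{Proofs of Facts from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Just after the extra key arrives, the two occupied sets satisfy $A\subseteq A'$ and $|A'\setminus A|\le1$. We check that each later key preserves this. If $A=G$, nothing changes. Otherwise, let $z$ be the key's first probe outside $A$. If $z\notin A'$, both sets gain $z$. If $z\in A'$, the smaller set becomes $A'$ and the larger gains at most one slot.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:assoc}]
Represent the keys as a Poisson process on $G\times[0,1]$, with the second coordinate giving the arrival time. By Lemma~\ref{lem:stable}, each $F_z$ is a nonincreasing function of this process. The first claim is then the Harris--FKG inequality \cite[Theorem 20.4]{LP}, and it implies $c\ge0$. Since $|F|=(n-N)_+$ is a $1$-Lipschitz function of $N$, we have $n\phi\|c\|_1=\Var|F|\le\Var N\le n$. Finally, $n\phi=un+\E(N-n)_+$, and $(N-n)_+\le(N-\E N)^2/(4un)$.
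\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Assume $k\le n$. In the Poisson table with mean $\lambda\le n$, let $X$ indicate that $S_k$ is full, and let $p(\lambda)=\E X$. Differentiating the Poisson weights gives $\lambda p'(\lambda)=\Cov(X,N)$. By the Harris--FKG inequality, $X$ has nonnegative covariance with $N+|F|=\max(N,n)$, and with each $-F_z$. For $z\in S_k$, the latter covariance equals $p\phi$. Hence
\[
np'(\lambda)\ge\Cov(X,N)\ge-\Cov(X,|F|)\ge kp\phi\ge kp\,(1-\lambda/n).
\]
Integrating $p'/p$ from $m$ to $n$ gives $p(m)\le e^{-\eps^2k/2}$. A Poisson variable with integer mean $m$ is at least $m$ with probability at least $1/2$, so $\Pr[T>k]\le2p(m)$.
\end{proof}

\section{Difference Profiles of Polynomial Offsets}

Write $e(x)=e^{2\pi ix}$, and let $\tn x$ be the distance from $x$ to the nearest integer. Fix a smooth function $W\ge0$, not identically zero, supported in $[1/2,3/4]$.

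\subsection{Degrees Below Two}\label{app:small}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
For $z\in\Z$, put $g(z)=\sum_jW(j/k)\,W(j^d-z)$. This function is supported on $S_k$. Since $j^d$ is equidistributed modulo $1$ for non-integer $d$, we have $\sum_zg(z)=\Theta(k)$. Let $\mu=g/\sum_zg(z)$. By Poisson summation,
\begin{equation}\label{eq:ghat}
\widehat g(\theta):=\sum_zg(z)e(\theta z)=\sum_{\ell\in\Z}\widehat W(\theta+\ell)\,U(\theta+\ell),
\qquad U(\xi):=\sum_jW(j/k)\,e(\xi j^d),
\end{equation}
where $\widehat W(\xi)=\int W(t)e(-\xi t)\,dt$ decays faster than any power of $|\xi|$.

Since $|U|$ is even, we estimate it for $\xi\ge0$. Put $X=\xi k^d$. A second Poisson summation gives
\[
U(\xi)=k\sum_{v\in\Z}I(X,kv),\qquad I(X,y)=\int W(t)\,e(Xt^d-yt)\,dt .
\]
We split at $X=k/4$, that is, at $\xi_0=k^{1-d}/4$.

\paragraph{Low frequencies.}
Let $X\le k/4$. For $v\ne0$, the phase has derivative of magnitude at least $k|v|/2$. Integrating by parts twice gives $I(X,kv)=O((kv)^{-2})$, and likewise $I(X,0)=O((1+X)^{-2})$. Thus $|U(\xi)|=O(k(1+X)^{-2})$, and
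\begin{equation}\label{eq:low}
\int_{|\xi|\le\xi_0}|U(\xi)|^2\,d\xi=O(k^{2-d}).
\end{equation}

\paragraph{High frequencies.}
Let $X\ge k/4$ and $\alpha=d/(d-1)$. The stationary phase formula \cite[Theorems 7.7.1 and 7.7.5]{Hor} gives, uniformly in $y$,
\[
I(X,y)=X^{-1/2}\,W_1(y/X)\,e(-a\,y^\alpha X^{1-\alpha})+O\big(X^{1/2}(X+|y|)^{-2}\big).
\]
Here $a=(d-1)d^{-\alpha}$, and $W_1$ is a fixed smooth function with compact support in $(0,\infty)$. Summing over $y=kv$,
\[
U(\xi)=kX^{-1/2}\sum_{v\ge1}W_1(kv/X)\,e(-\omega v^\alpha)+O(1),\qquad\omega=a\,k^\alpha X^{1-\alpha}.
\]
Consider a range $X\in[X_0,2X_0]$, and put $M=X_0/k$. Only $v=\Theta(M)$ contribute. The variable $\omega$ runs over $[2^{1-\alpha}\omega_0,\omega_0]$, where $\omega_0=aX_0M^{-\alpha}$, and averages over $X$ and over $\omega$ are comparable.

Write $W_1(s)=\int w(t)s^{it}\,dt$ with $w$ integrable, and split the range of $v$ into $O(1)$ dyadic blocks. By Minkowski's inequality, it suffices to bound the fourth moment of $\sum_vb_ve(-\omega v^\alpha)$ over one block, where $|b_v|\le1$ and $b_v$ does not depend on $\omega$. Majorize the range of $\omega$ by a Fej\'er kernel and expand the fourth power. The moment is then at most a constant times the number of quadruples with $|v_1^\alpha+v_2^\alpha-v_3^\alpha-v_4^\alpha|\le1/\omega_0$. By Theorem~\ref{thm:rs}, this number is $O(M^\eta(M^2+M^4/X_0))$ for any fixed $\eta>0$. The same bound holds trivially for $M=O(1)$, since $M\ge1/4$.

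The average of $|U|^4$ over the range is therefore
\[
O\big(k^4X_0^{-2}\,M^\eta\,(M^2+M^4/X_0)\big)=O\big(X_0^\eta\,(k^2+X_0)\big).
\]
Since $X\le\xi k^2$ and $\widehat W$ decays rapidly, summing over dyadic ranges gives
\begin{equation}\label{eq:high}
\int_{|\xi|>\xi_0}|\widehat W(\xi)|\,|U(\xi)|^4\,d\xi\le k^{2+o(1)}.
\end{equation}

\paragraph{The decomposition.}
On $[-1/2,1/2]$, write $\widehat g=A+B$ with $A(\theta)=\widehat W(\theta)U(\theta)\one[|\theta|\le\xi_0]$. By \eqref{eq:low}, $\int|A|^2=O(k^{2-d})$. By \eqref{eq:ghat}, H\"older's inequality, and \eqref{eq:high}, $\int|B|^4\le k^{2+o(1)}$. We may write $|\widehat g|^2=h_1+h_2$ with $0\le h_1\le2|A|^2$ and $0\le h_2\le2|B|^2$.

Taking Fourier coefficients splits the autocorrelation of $g$ into two parts. The first has supremum $O(k^{2-d})$, and by Parseval the second has $\ell^2$ norm at most $k^{1+o(1)}$. The autocorrelation is supported on $|z|<n/2$, so we restrict both parts to this range and view them on $\Z_n$. Now divide by $(\sum_zg(z))^2$, and include the constant $-1/n=O(k^{-d})$ in the first part.
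\end{proof}

\subsection{Quadratic Offsets Modulo the Table Size}\label{app:quad}

\begin{proof}[Proof of Lemma~\ref{lem:quad}]
Let $\mu(r_j)$ be proportional to $W(j/k)$, and put $U(a)=\sum_jW(j/k)\,e(ar_j/n)$. By Parseval's identity, it suffices to prove
\begin{equation}\label{eq:fourth}
\sum_{a\in\Z_n\setminus\{0\}}|U(a)|^4=O(nk^2\log k).
\end{equation}
Let $\theta=2a/n$ in the prime form and $\theta=a/n$ in the triangular form. Modulo $1$, it takes each nonzero multiple of $1/n$ once.

Expanding the square and summing by parts twice,
\[
|U(a)|^2\le\sum_{|u|\le k}\Big|\sum_jW\Big(\frac{j+u}k\Big)W\Big(\frac jk\Big)e(\theta uj)\Big|
=O\Big(\sum_{|u|\le k}\frac{k}{(1+k\tn{\theta u})^2}\Big).
\]
Let $N(\theta)$ count the integers $|u|\le2k$ with $\tn{\theta u}\le1/k$. Taking differences shows that any arc of length $1/k$ contains $\theta u$ for at most $N(\theta)$ integers $|u|\le k$. Hence $|U(a)|^2=O(kN(\theta))$. The values of $a$ with $N(\theta)\le18$ contribute $O(nk^2)$ to \eqref{eq:fourth}.

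Suppose $N(\theta)>18$. The points $(u,\theta u-v)$ with $u,v\in\Z$ form a lattice of determinant $1$, and $N(\theta)$ counts its points in a centered box of area $8$. By Pick's theorem, these points must be collinear. So they are the multiples $-s,\ldots,s$ of a single vector, where $N(\theta)=2s+1$. This gives an integer $q$ with
\[
1\le q\le2k/s,\qquad\tn{q\theta}\le1/(ks).
\]

\paragraph{The case $q\theta\notin\Z$.}
For fixed $q$, as $\theta$ ranges over all multiples of $1/n$, the value $q\theta$ is uniform on a finite subgroup of the circle. So at most $2\eta n$ values of $\theta$ have $0<\tn{q\theta}\le\eta$. The number of $\theta$ with $s\ge\sigma$ is therefore at most $(2k/\sigma)\cdot2n/(k\sigma)=4n/\sigma^2$. Each of the $O(\log k)$ dyadic ranges of $s$ thus contributes $O(nk^2)$ to \eqref{eq:fourth}.

\paragraph{The case $q\theta\in\Z$.}
Here $\theta=b/q_0$ in lowest terms, where $q_0$ divides $n$ and $2\le q_0<k$. This can happen only in the triangular form, so $q_0$ is even and $b$ is odd. The function $\psi(j)=e(bj(j+1)/(2q_0))$ satisfies $\psi(j+q_0)=-\psi(j)$. It therefore has period $2q_0$ and mean zero. Its Fourier coefficients are normalized quadratic Gauss sums, of modulus at most $q_0^{-1/2}$. Expanding $\psi$ and summing by parts twice,
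\[
|U(a)|=O\Big(q_0^{-1/2}\sum_{0<|\ell|\le q_0}k\,\Big(\frac{q_0}{k|\ell|}\Big)^2\Big)=O\big(q_0^{3/2}/k\big)=O(\sqrt k).
\]
These values of $a$ also contribute $O(nk^2)$, which proves \eqref{eq:fourth}.
\end{proof}

\end{document}
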